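\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\title[Classifying Singular Limit Laminations]{Classifying the Singular Limit Laminations of Embedded Minimal Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine which laminations and singular sets arise from embedded minimal planar domains in $\Real^3$ whose boundaries go to infinity. By work of Colding and Minicozzi, a singular limit is a closed family of parallel planes together with a closed subset of their union. We show that every such pair is a limit of connected surfaces. If the surfaces must be connected within bounded regions, as in Bernstein's zig-zag sequence, then a pair occurs exactly when the heights of the planes form an interval and the height function maps the singular set properly onto it.
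\end{abstract}

\maketitle

\section{Introduction}

T. H. Colding and W. P. Minicozzi \cite{CM4} describe how curvature can blow up along a sequence of embedded minimal disks whose boundaries lie on spheres $\partial B_{R_i}$ with $R_i\to\infty$. A subsequence converges to a foliation of $\Real^3$ by parallel planes away from a curve $\cS$, and W. H. Meeks \cite{Meeks} showed that this curve is a line orthogonal to the planes. Disks in a fixed domain have more freedom: $\cS$ can be a $C^{1,1}$ curve \cite{MeeksWeber} or any closed subset of a segment \cite{HoffmanWhite,Kleene}. Even then, B. White \cite{White} showed that $\cS$ is locally contained in a $C^1$ curve.

In \cite{CM5}, Colding and Minicozzi treat planar domains, that is, surfaces of genus zero. Call a sequence $\Sigma_i\subset\overline B_{R_i}$ of compact connected embedded minimal planar domains \emph{admissible} if $\partial\Sigma_i\subset\partial B_{R_i}$ and $R_i\to\infty$. If the curvature of such a sequence blows up, then after a rotation a subsequence converges to the lamination $\cL_I$ whose leaves are the planes $\set{x_3=t}$, $t\in I$, for some closed set $I\subset\Real$. The convergence is smooth away from a closed singular set $\cS\subset\Real^2\times I$. When $\cS$ is formed by shrinking necks, its structure is left open in \cite{CM5}.

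Few examples have been available. The properly embedded minimal planar domains in $\Real^3$ are the plane, the catenoid, the helicoid and Riemann's surfaces \cite{MPR}, and the singular sets they produce lie in one or two lines. J. Bernstein \cite{Bernstein} found two further limits. In the first, the \emph{zig-zag sequence}, $I=\Real$ and catenoidal necks alternate between two vertical lines. Points of $\Sigma_i\cap B_r$ at different heights are connected in $\Sigma_i\cap B_{2r}$, yet their intrinsic distance diverges, so the chord arc bounds of \cite{CMCY} fail for planar domains. In the second, the limit is a plane of multiplicity three with two singular points. To our knowledge, no other singular limits of connected surfaces have been recorded.

In this paper we find all of the possible limits. We begin with sequences that, like the zig-zag sequence, are connected within bounded regions. Call $\Sigma_i$ \emph{uniformly connected} if for each $r>0$ there is an $r'>r$ so that, for large $i$, $\Sigma_i\cap B_r$ lies in one component of $\Sigma_i\cap B_{r'}$. Convergence to a pair $(\cL_I,\cS)$ is made precise in Definition \ref{ConvDef}, and $T_\epsilon(\cS)$ denotes the $\epsilon$-neighborhood of $\cS$.

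\begin{thm}\label{ConnThm}
Let $I\subset\Real$ and $\cS\subset\Real^2\times I$ be non-empty closed sets. There is a uniformly connected admissible sequence converging to $(\cL_I,\cS)$ if and only if $I$ is an interval and $x_3:\cS\to I$ is proper and onto. In this case the radii $R_i\to\infty$ may be prescribed and the sequence chosen so that
\begin{enumerate}
\item\label{CT1} For $\epsilon>0$ and $i$ large, each component of $\Sigma_i\backslash T_\epsilon(\cS)$ is a single-valued graph over a subset of $\set{x_3=0}$;
\item\label{CT2} If $0<r<r'$ and $\cS\cap\set{|x_3|\leq r}\subset B_{r'}$, then for $i$ large $\Sigma_i\cap B_r$ lies in one component of $\Sigma_i\cap B_{r'}$;
\item\label{CT3} If $x_i^\pm\in\Sigma_i$ and $\liminf|x_3(x_i^+)-x_3(x_i^-)|>0$, then $\dist^{\Sigma_i}(x_i^-,x_i^+)\to\infty$;
\item\label{CT4} Each $\Sigma_i$ is a piece of a complete immersed minimal surface of genus zero and finite total curvature.
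\end{enumerate}
\end{thm}

The interval may be a point or unbounded. Taking $\cS=\set{(\pm1,0)}\times\Real$ and $r'=2r$, for $r>1$, recovers Theorem 1.1 of \cite{Bernstein}. However, $\cS$ may equally be any finite number of vertical lines, a half-line transverse to the leaves, the graph over the $x_3$-axis of any continuous map, a solid cylinder, any compact connected set, or any compact subset of a horizontal plane. In particular, every Hausdorff dimension in $[0,3]$ occurs, and the leaves can fill exactly a slab or a half-space.

Without uniform connectedness, the theorem of Colding and Minicozzi has a full converse.

\begin{thm}\label{AllThm}
Let $I\subset\Real$ be a non-empty closed set, let $\cS\subset\Real^2\times I$ be closed and let $R_i\to\infty$. Then there is an admissible sequence with these radii that converges to $(\cL_I,\cS)$.
\end{thm}

For disconnected surfaces this would be immediate, as one could use disjoint pieces of planes and small catenoids. In our examples the pieces are joined by necks that escape to infinity. Finally, we determine when the second example of \cite{Bernstein} has an analogue with other multiplicities.

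\begin{thm}\label{MultThm}
Let $\cS$ be a non-empty finite subset of $\set{x_3=0}$. There is an admissible sequence converging to $(\cL_{\set0},\cS)$ with multiplicity $m$ if and only if $m>\#\cS$.
\end{thm}

The examples of \cite{Bernstein} are obtained by reflecting a single annulus. Ours have no symmetry and come from a gluing theorem, Theorem \ref{MainThm}, whose constants do not depend on the number of necks. We join copies of the plane by opening nodes, as in work of M. Traizet \cite{Traizet} and, for infinitely many necks, of Morabito and Traizet \cite{MorabitoTraizet} and Chen and Traizet \cite{ChenTraizet}. In those papers the necks must satisfy balancing equations. We avoid these by letting the sheets tilt. A neck of size $\tau$ is balanced by rotating the next sheet through an angle $O(\tau)$, while it holds the two sheets a distance of order $\tau\log(1/\tau)$ apart. Hence they can only cross far away. To carry this out we use spinors with simple poles, as Kusner and Schmitt \cite{KusnerSchmitt} and Kato, Umehara and Yamada \cite{KUY} do for surfaces with embedded ends, written in the quaternionic notation of \cite{KPP}. The restrictions in Theorem \ref{ConnThm} follow from \cite{CM5} and a maximum principle argument that uses a function of Collin, Kusner, Meeks and Rosenberg \cite{CKMR}.

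\section{Preliminaries}

We write $\Real^3=\Cx\times\Real$, let $\Pi:\Real^3\to\Cx$ be the projection and set $P_t=\set{x_3=t}$. Open balls in $\Real^3$ and open disks in $\Cx$ are denoted by $B_r(x)$ and $D_r(p)$, with the center omitted when it is $0$. A \emph{graph} is always a single-valued graph over a subset of $\Cx$. For a surface $\Sigma$, we let $A$ be the second fundamental form and $\nabla$ the tangential gradient. Thus $|\nabla x_3|$ is the sine of the angle between the tangent plane and $P_0$.

\begin{defn}\label{ConvDef}
An admissible sequence \emph{converges to} $(\cL_I,\cS)$ if
\begin{enumerate}
\item\label{Conv1} $\dist(x,\Sigma_i)\to\dist(x,\Cx\times I)$ for all $x\in\Real^3$;
\item\label{Conv2} $\sup_{\Sigma_i\cap K}|\nabla x_3|\to0$ for each compact $K\subset\Real^3\backslash\cS$;
\item\label{Conv3} $\sup_{\Sigma_i\cap B_\epsilon(y)}|A|\to\infty$ for each $y\in\cS$ and $\epsilon>0$.
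\end{enumerate}
When $I=\set0$, the convergence has \emph{multiplicity} $m$ if, for each compact $K\subset\Cx\backslash\Pi(\cS)$ and large $i$, $\Sigma_i\cap(K\times[-1,1])$ consists of $m$ disjoint graphs over $K$.
\end{defn}

By Item \eqref{Conv2} and elliptic estimates, away from $\cS$ the $\Sigma_i$ are locally unions of graphs that converge smoothly to leaves of $\cL_I$. In particular, $\cS$ is exactly the set where the curvature blows up.

The next statement combines the no mixing theorem and the structure theorems in the introduction of \cite{CM5} with the case of disks \cite{CM4,Meeks}. We use it only in Section \ref{RestrictSec}.

\begin{thm}[Colding--Minicozzi]\label{CMThm}
Let $\Sigma_i$ be admissible and suppose that $\sup_{\Sigma_i\cap B_r}|A|\to\infty$ for some $r$. After passing to a subsequence and rotating, $\Sigma_i$ converges to a pair $(\cL_I,\cS)$ for which one of the following holds:
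\begin{enumerate}
\item\label{CMa} $I=\Real$ and $\cS$ consists of one or two vertical lines;
\item\label{CMb} Each $y\in\cS$ is a limit of non-contractible closed curves $\gamma_i\subset\Sigma_i$. Moreover, there are a point $y'\in P_{x_3(y)}$, possibly equal to $y$, and graphs in $\Sigma_i$ that converge smoothly to $P_{x_3(y)}\backslash\set{y,y'}$.
\end{enumerate}
\end{thm}

We may take $\gamma_i$ to be simple, by putting it in general position and passing to a subloop. As $\Sigma_i$ is planar, $\gamma_i$ then separates $\Sigma_i$ and both sides meet $\partial\Sigma_i$. If $\Sigma_i$ is already known to converge to $(\cL_I,\cS)$ and $\cS\neq\Real^3$, then no rotation is needed. Indeed, the direction of the leaves is determined by Item \eqref{Conv1} of Definition \ref{ConvDef} when $I\neq\Real$, and by Item \eqref{Conv2} when $I=\Real$.

Let $\rho=|\Pi|$ be the distance to the $x_3$-axis. The first function below is from \cite{CKMR}.

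\begin{lem}\label{SubLem}
On any minimal surface, $x_3^2-\log\rho$ is subharmonic where $\rho\geq1$, and $\log|x-y|$ is subharmonic where $x\neq y$.
\end{lem}
\begin{proof}
Let $\mathbf n$ be the unit normal. As $\log\rho$ is harmonic in $\Real^3$,
\[
|\Delta_\Sigma\log\rho|=|\mathrm{Hess}(\log\rho)(\mathbf n,\mathbf n)|\leq\rho^{-2}|\Pi(\mathbf n)|^2=\rho^{-2}|\nabla x_3|^2,
\]
while $\Delta_\Sigma x_3^2=2|\nabla x_3|^2$. Finally, $\Delta_\Sigma\log|x-y|=2((x-y)\cdot\mathbf n)^2|x-y|^{-4}$.
\end{proof}

We write the quaternions as $\Cx\oplus\Cx\jj$, where $\ii$ is the imaginary unit of $\Cx$ and $\jj z=\bar z\jj$. We identify $(z,t)\in\Real^3$ with the imaginary quaternion $\jj z+t\ii$ and set $\Vect(q)=\frac12(q-\bar q)$. For a unit quaternion $v$, the map $x\mapsto\bar vxv$ is a rotation of $\Real^3$. If $s_1,s_2$ are holomorphic functions of $z$ and $\psi=s_1+s_2\jj$, then $\bar\psi\jj=\jj s_1+s_2$ and so
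\begin{equation}\label{SpinEqn}
\bar\psi\,\jj\,dz\,\psi=\left(s_1^2\,dz+\overline{s_2^2\,dz},\ 2\Imag(s_1s_2\,dz)\right).
\end{equation}
This $\Real^3$-valued form is closed, its primitives are harmonic and its norm is $|\psi|^2|dz|$. Hence, where $\psi\neq0$, a primitive is a conformal minimal immersion. Its Gauss map is a M\"obius transformation of $s_2/s_1$.

\section{Restrictions on the limit}\label{RestrictSec}

We first prove that the conditions in Theorems \ref{ConnThm} and \ref{MultThm} are necessary. A uniformly connected sequence has necks at every intermediate height:

\begin{lem}\label{OntoLem}
Suppose a uniformly connected admissible sequence converges to $(\cL_I,\cS)$. If $t^-<t<t^+$ and $t^\pm\in I$, then $P_t\cap\cS\neq\emptyset$.
\end{lem}
\begin{proof}
Take $r>\max|t^\pm|$ and the corresponding $r'$. If $P_t\cap\cS=\emptyset$, then $K=\overline D_{r'+1}\times[t-\delta,t+\delta]$ misses $\cS$ for some $0<\delta<\min|t^\pm-t|$. For large $i$, a path in $\Sigma_i\cap B_{r'}$ joins a point below $P_{t-\delta}$ to a point above $P_{t+\delta}$. It passes through some $x_i\in P_t$. Since $|\nabla x_3|\to0$ uniformly in $K$, the component of $\Sigma_i\cap(\overline D_{r'}\times\Real)$ through $x_i$ is, for large $i$, a graph over $\overline D_{r'}$ contained in $K$. This component contains the path, which is a contradiction.
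\end{proof}

On the other hand, a distant neck disconnects the surface near the origin, because both of its sides spread out along a whole plane:

\begin{prop}\label{ProperProp}
Suppose an admissible sequence converges to $(\cL_I,\cS)$ and satisfies Item \eqref{CMb} of Theorem \ref{CMThm}. Let $0<r<r'$. If $\Sigma_i\cap B_r$ lies in one component of $\Sigma_i\cap B_{r'}$ for large $i$, then $\cS\cap\set{|x_3|<r}\subset\overline B_{r'}$.
\end{prop}
\begin{proof}
Suppose $y\in\cS$ has $|x_3(y)|<r$ and $|y|>r'$, and take $\gamma_i$ and $y'$ as in Theorem \ref{CMThm}. For large $i$, $\gamma_i$ misses $B_{r'}$, so one component $Z_i$ of $\Sigma_i\backslash\gamma_i$ has closure disjoint from $B_r$. After a fixed vertical translation and dilation we may assume that $y,y'\in P_0$ and that $\overline Z_i$ misses $\overline D_1\times[-1,1]$. On $E=\set{\rho\geq1,\ |x_3|\leq1}$ consider
\[
\chi=x_3^2-\log\rho+\tfrac13\log|x-y|+\tfrac13\log|x-y'|.
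\]
This function is bounded above and tends to $-\infty$ at $y$, at $y'$ and at infinity.

Fix $s\in(0,\frac12)$ with $s\neq|y-y'|$. As $Z_i$ joins $\gamma_i$ to $\partial\Sigma_i$, for large $i$ it contains a point $w_i$ with $|w_i-y|=s$. Necessarily $w_i\in E$. Choose $C_0\geq1$, independent of $i$, with $\chi\leq C_0$ on $E$ and $\chi(w_i)\geq-C_0$, and set
\[
\phi=x_3+\frac{\chi}{8C_0}.
\]
Then $\phi(w_i)\geq-\frac58$, while $\phi\leq-\frac78$ on $E\cap P_{-1}$. Choose $\eta\in(0,\frac12)$ small and $T$ large so that $\chi\leq-16C_0$, and hence $\phi\leq-1$, on
\[
E'=E\cap\left(\set{\rho\geq T}\cup B_{2\eta}(y)\cup B_{2\eta}(y')\right).
\]
We also require that $\overline D_\eta(\Pi y)$ and $\overline D_\eta(\Pi y')$ lie in $D_T$ and are disjoint or equal.

Now fix $i$ so large that $\gamma_i\subset B_\eta(y)$, that $\partial\Sigma_i$ misses $\overline D_T\times[-1,1]$, and that $\Sigma_i$ contains the graph of a function $u$ on $\overline D_T\backslash(D_\eta(\Pi y)\cup D_\eta(\Pi y'))$ with $|u|<\eta$. This graph is connected, misses $\gamma_i$ and meets $\overline D_1\times[-1,1]$, so it misses $\overline Z_i$. Extend $u$ continuously to $\overline D_T$, keeping $|u|<\eta$. The extended graph meets $\overline Z_i$ only in $E'$. Reflection through $P_0$ preserves $\chi$, so we may assume that $w_i$ belongs to the compact set
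\[
K=\overline Z_i\cap\set{\rho\leq T,\ -1\leq x_3\leq u\circ\Pi}\subset E.
\]
The maximum of $\phi$ on $K$ is at least $-\frac58$. Hence a maximum point lies neither in $E'$ nor in $P_{-1}$, and so $K$ contains a neighborhood of it in the interior of $Z_i$. By Lemma \ref{SubLem} and the strong maximum principle, the compact set of maximum points is open in $Z_i$. It is therefore all of $Z_i$, which is impossible as $Z_i$ meets $\partial\Sigma_i$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{ConnThm}]
Apply Theorem \ref{CMThm}, rotating if $\cS=\Real^3$. In its first case $x_3|_\cS$ is clearly proper, and in its second case this follows from Proposition \ref{ProperProp}. Thus $x_3(\cS)$ is a non-empty closed subset of $I$. By Lemma \ref{OntoLem}, $I$ is an interval whose interior lies in $x_3(\cS)$. Hence $x_3(\cS)=I$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{MultThm}]
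Write $\cS=\set{y_1,\ldots,y_n}$. As $I\neq\Real$, a subsequence satisfies Item \eqref{CMb} of Theorem \ref{CMThm}. Fix $\eta>0$ small and $T$ large. For large $i$, non-contractible simple closed curves in the balls $B_{\eta/2}(y_j)$ cut $\Sigma_i$ into $n+1$ pieces. None of these is a disk, so each one meets some $\partial B_\eta(y_j)$, at a height that tends to $0$. Each piece therefore meets one of the $m$ graphs over $\overline D_T\backslash\bigcup_jD_{\eta/2}(\Pi y_j)$. These graphs are connected and miss the curves, so $m\geq n+1$.
\end{proof}

\section{Planar domains with prescribed necks}

\begin{defn}
Let $M\geq1$ and $0<\epsilon_0\leq\frac1{4M}$. An \emph{$(M,\epsilon_0)$-configuration} consists of an integer $N\geq1$, points $p_1,\ldots,p_N\in\overline D_1$, scales $\tau_1,\ldots,\tau_N\in(0,\epsilon_0]$ and heights $-1\leq h_0<\cdots<h_N\leq1$ so that
\begin{equation}\label{ConfigEqn}
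|p_{k+1}-p_k|\geq\frac1M,\qquad\frac1M\leq\frac{\tau_{k+1}}{\tau_k}\leq M,\qquad h_k-h_{k-1}=4\tau_k\log\frac1{\tau_k}.
\end{equation}
\end{defn}

Given a configuration, set $t_k=\frac12(h_{k-1}+h_k)$, $Q_k=(p_k,t_k)$ and $\cQ=\set{Q_1,\ldots,Q_N}$. These are the intended positions of the necks. Their total size satisfies
\begin{equation}\label{SigmaEqn}
\sigma:=\sum_{k=1}^N\tau_k\leq\frac1{2\log(1/\max_k\tau_k)},
\end{equation}
regardless of $N$. For $0\leq k\leq N$, the model for the $k$th sheet is the graph $Y_k(\xi)=(\xi,u_k(\xi))$, where
\begin{gather*}
\xi\in W_k=\overline D_4\backslash\left(D_{\tau_k}(p_k)\cup D_{\tau_{k+1}}(p_{k+1})\right),\\
u_k(\xi)=h_k+2\tau_k\log|\xi-p_k|-2\tau_{k+1}\log|\xi-p_{k+1}|.
\end{gather*}
Here and below, terms that involve $p_0$ or $p_{N+1}$ are omitted, and $\tau_0=\tau_1$ in error terms. Gluing each $W_{k-1}$ to $W_k$ along the circle $\gamma_k=\partial D_{\tau_k}(p_k)$ gives a compact connected planar domain $W$.

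\begin{thm}\label{MainThm}
For each $M\geq1$ there are constants $\epsilon_0,C>0$ so that, for each $(M,\epsilon_0)$-configuration, there is a minimal embedding $X:W\to\Real^3$ with the following properties:
\begin{enumerate}
\item\label{MT1} $|X-Y_k|\leq C\sigma$ and $|dX|\geq\frac14|d\xi|$ on $W_k$;
\item\label{MT2} $|\nabla x_3|\,\dist(\cdot,\cQ)\leq C\sigma$ on $X(W)$;
\item\label{MT3} Each $X(W_k)\backslash T_{C\sigma}(\cQ)$ is a graph;
\item\label{MT4} $X(\gamma_k)\subset B_{C\sigma}(Q_k)$ and $|A|\geq\frac1{2\tau_k}$ along $X(\gamma_k)$;
\item\label{MT5} $X$ extends to a complete minimal immersion of finite total curvature of a sphere with $N+1$ punctures.
\end{enumerate}
\end{thm}

The proof occupies the next two sections. Throughout it, $C$ and the constants implicit in $O(\cdot)$ depend only on $M$. We decrease $\epsilon_0$ finitely many times, again depending only on $M$. On $W_k$ we let $r$ be the distance from $\xi$ to the nearer of $p_k$ and $p_{k+1}$, so that $\tau_k/M\leq r\leq5$. We begin with some properties of the model.

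\begin{lem}\label{ModelLem}
For $1\leq k\leq N$, on $W_k$ and $W_{k-1}$ respectively,
\begin{equation}\label{HeightEqn}
u_k\geq t_k+2\tau_k\log\frac{|\xi-p_k|}{\tau_k}-C\tau_k,\qquad u_{k-1}\leq t_k-2\tau_k\log\frac{|\xi-p_k|}{\tau_k}+C\tau_k.
\end{equation}
For $0\leq k\leq N$, one has $|u_k-h_k|\leq C\tau_k\log(1/\tau_k)$ on $W_k$. Moreover, if $j\in\set{k,k+1}$ and $r=|\xi-p_j|$, then $|Y_k(\xi)-Q_j|\leq Cr$.
\end{lem}
\begin{proof}
By \eqref{ConfigEqn},
\begin{equation}\label{ExactEqn}
\begin{aligned}
u_k&=t_k+2\tau_k\log\frac{|\xi-p_k|}{\tau_k}-2\tau_{k+1}\log|\xi-p_{k+1}|,\\
u_{k-1}&=t_k-2\tau_k\log\frac{|\xi-p_k|}{\tau_k}+2\tau_{k-1}\log|\xi-p_{k-1}|.
\end{aligned}
\end{equation}
Each distance $|\xi-p_j|$ that appears lies between $\tau_j$ and $5$, which gives the first two claims. For the last, the distance to the farther center is at least $\frac1{2M}$, and $\tau_j\leq r$ and $\tau_j\log(r/\tau_j)\leq r$.
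\end{proof}

\section{Closing the periods}

We first realize $W$ as a subset of the Riemann sphere $\hat\Cx$. Let $\xi_0$ be the standard coordinate and define $\xi_1,\ldots,\xi_N:\hat\Cx\to\hat\Cx$ by
\begin{equation}\label{NodeEqn}
(\xi_{k-1}-p_k)\,\overline{(\xi_k-p_k)}=\tau_k^2.
\end{equation}
Set $z_k=\xi_k$ for $k$ even and $z_k=\bar\xi_k$ for $k$ odd. Each $z_k$ is a M\"obius transformation, whose pole we call $a_k$. The disks
\[
U_k=\set{|\xi_{k-1}-p_k|<\tau_k}=\set{|\xi_k-p_k|>\tau_k}
\]
satisfy $\overline U_{k+1}\subset U_k$ by \eqref{ConfigEqn}, and $\xi_{k-1}=\xi_k$ on $\partial U_k$. Their boundaries cut $\hat\Cx$ into the closed sheets
\[
S_k=\set{|\xi_k-p_k|\geq\tau_k,\ |\xi_k-p_{k+1}|\geq\tau_{k+1}},\qquad0\leq k\leq N,
\]
and $a_k$ is interior to $S_k$. Using $\xi=\xi_k$, we identify $W_k$ with $S_k\cap\set{|\xi_k|\leq4}$ and $\gamma_k$ with $\partial U_k$. Then $W$ lies in $\hat W=\hat\Cx\backslash\set{a_0,\ldots,a_N}$, and the $\gamma_k$ generate $H_1(\hat W)$.

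On $\hat W$ define the quaternion valued functions
\[
g_k=-\frac{\ii\tau_k}{\xi_{k-1}-p_k}\,\jj,\qquad G_0=1,\qquad G_k=g_1g_2\cdots g_k.
\]
By \eqref{NodeEqn},
\[
g_k^{-1}=\frac{\ii\tau_k}{\xi_k-p_k}\,\jj\qquad\text{and}\qquad d\bar\xi_k=\left(\frac{\ii\tau_k}{\xi_{k-1}-p_k}\right)^2d\xi_{k-1}.
\]
Since moving $\jj$ past a complex number conjugates it, induction gives $G_k=\mu_k\jj^k$, where $\mu_k$ is holomorphic on $\hat W$ and $\mu_k^2\,d\xi_0=dz_k$. Consequently,
\begin{equation}\label{ChangeEqn}
\bar G_k\,\jj\,d\xi_0\,G_k=\jj\,d\xi_k\qquad\text{and}\qquad\bar g_k\,\jj\,d\xi_{k-1}\,g_k=\jj\,d\xi_k.
\end{equation}
Given unit quaternions $v_0,\ldots,v_N$, set
\[
\psi=\sum_{k=0}^NG_kv_k,\qquad\Omega=\bar\psi\,\jj\,d\xi_0\,\psi,\qquad\psi_k=G_k^{-1}\psi.
\]
The two complex components of $\psi$ are linear combinations of the $\mu_k$. They are therefore rational and holomorphic on $\hat W$, and $\Omega$ is a form of the type \eqref{SpinEqn}. By \eqref{ChangeEqn}, $\Omega=\bar\psi_k\,\jj\,d\xi_k\,\psi_k$ for each $k$, where
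\begin{equation}\label{SeriesEqn}
\psi_k=v_k+\sum_{l>k}g_{k+1}\cdots g_l\,v_l+\sum_{l<k}g_k^{-1}\cdots g_{l+1}^{-1}\,v_l.
\end{equation}

Only neighboring sheets interact strongly. To state this, for $K\geq1$ let
\[
\cN_k(K)=\set{K^{-1}\tau_k\leq|\xi_{k-1}-p_k|\leq K\tau_k}=\set{K^{-1}\tau_k\leq|\xi_k-p_k|\leq K\tau_k}.
\]

\begin{lem}\label{TailLem}
For any choice of the unit quaternions $v_k$ the following holds:
\begin{enumerate}
\item\label{Tail1} On $S_k\backslash\set{a_k}$, $|g_k^{-1}|\leq1$, $|g_{k+1}|\leq1$ and $\psi_k=v_k+g_k^{-1}v_{k-1}+g_{k+1}v_{k+1}+O(\tau_k)$;
\item\label{Tail2} If $K\epsilon_0\leq\frac1{4M}$, then $\psi_{k-1}=v_{k-1}+g_kv_k+O(K\tau_k)$ on $\cN_k(K)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{ConfigEqn}, $|g_l|\leq2M\tau_l\leq\frac12$ wherever $|\xi_{l-1}-p_{l-1}|\leq\frac1{2M}$. This includes the complement of $U_{l-1}$, and so $S_k$ for $k\leq l-2$. In the same way, $|g_l^{-1}|\leq2M\tau_l\leq\frac12$ wherever $|\xi_l-p_{l+1}|\leq\frac1{2M}$. This includes $\overline U_{l+1}$, and so $S_k$ for $k\geq l+1$. The bounds on $g_k^{-1}$ and $g_{k+1}$ in Item \eqref{Tail1} are the definition of $S_k$. Summing two geometric series, the remaining terms of \eqref{SeriesEqn} contribute at most $4M(\tau_{k+2}+\tau_{k-1})\leq C\tau_k$.

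On $\cN_k(K)\subset S_{k-1}\cup S_k$ one has $|g_k|\leq K$, and both $|\xi_{k-1}-p_k|$ and $|\xi_k-p_k|$ are at most $\frac1{4M}$. Hence $|g_l|\leq2M\tau_l$ for all $l>k$ and $|g_l^{-1}|\leq2M\tau_l$ for all $l<k$. Item \eqref{Tail2} follows by the same summation.
\end{proof}

\begin{prop}\label{PeriodProp}
There are unit quaternions with $v_0=1$ and $|v_k-v_{k-1}|\leq C\tau_k$ for which $\Omega$ is exact on $\hat W$.
\end{prop}
\begin{proof}
By \eqref{ChangeEqn} and Item \eqref{Tail2} of Lemma \ref{TailLem} with $K=1$, along $\gamma_k$
\[
\Omega=\bar v_{k-1}\,\jj\,d\xi_{k-1}\,v_{k-1}+\bar v_k\,\jj\,d\xi_k\,v_k+2\Vect\left(\bar v_{k-1}\,\jj\,d\xi_{k-1}\,g_kv_k\right)+O(\tau_k)|d\xi_{k-1}|.
\]
The first two terms are exact. Orienting $\gamma_k$ counterclockwise in the coordinate $\xi_{k-1}$, one has $\int_{\gamma_k}\jj\,d\xi_{k-1}\,g_k=\jj(2\pi\tau_k)\jj=-2\pi\tau_k$. Therefore
\begin{equation}\label{PeriodEqn}
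\int_{\gamma_k}\Omega=-4\pi\tau_k\Vect(\bar v_{k-1}v_k)+O(\tau_k^2),
\end{equation}
uniformly in the choice of the $v_l$.

For $b=(b_1,\ldots,b_N)\in(\overline B_1)^N$, viewed as a list of imaginary quaternions, let $v_0=1$ and $v_k=v_{k-1}\bigl(\sqrt{1-|b_k|^2}+b_k\bigr)$. Then $\Vect(\bar v_{k-1}v_k)=b_k$. Define a continuous map $F$ by
\[
F_k(b)=b_k+\frac1{4\pi\tau_k}\int_{\gamma_k}\Omega.
\]
By \eqref{PeriodEqn}, $|F_k(b)|\leq C\tau_k\leq1$ once $\epsilon_0$ is small. Brouwer's theorem gives a fixed point of $F$ in $(\overline B_1)^N$. At this point all the periods vanish and $|v_k-v_{k-1}|\leq2|b_k|\leq C\tau_k$.
\end{proof}

\section{Concluding the proof}

Take the $v_k$ from Proposition \ref{PeriodProp} and let $X:\hat W\to\Real^3$ be a primitive of $\Omega$. The rotations $\cR_k(x)=\bar v_kxv_k$ satisfy $\cR_0=\mathrm{id}$ and $\|\cR_k-\cR_{k-1}\|\leq C\tau_k$. By Lemma \ref{TailLem}, on $S_k\backslash\set{a_k}$
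\[
\psi_k=(1+f_k\jj)v_k+O(\tau_k),\qquad f_k=\frac{\ii\tau_k}{\xi-p_k}-\frac{\ii\tau_{k+1}}{\xi-p_{k+1}},
\]
where $|f_k|\leq2$. As $|1+f_k\jj|\geq1$, for $\epsilon_0$ small $|dX|=|\psi_k|^2|d\xi|\geq\frac14|d\xi|$ there. Hence $X$ is a complete minimal immersion. Its Gauss map is rational, so it has finite total curvature.

Notice that $2\Imag(f_k\,d\xi)=du_k$ and $|f_k|\leq C\tau_k/r$ on $W_k$. Thus \eqref{SpinEqn} gives
\begin{equation}\label{DiffEqn}
|dX-\cR_k\,dY_k|\leq C\left(\tau_k+\frac{\tau_k^2}{r^2}\right)|d\xi|\quad\text{on }W_k,
\end{equation}
and, since $\|\cR_k-\mathrm{id}\|\leq C\sigma$,
\begin{equation}\label{SlopeEqn}
|dX-(d\xi,0)|\leq C\left(\sigma+\frac{\tau_k}r\right)|d\xi|\quad\text{on }W_k.
\end{equation}
We will integrate these estimates along \emph{standard paths}. In a disk from which at most two disjoint interior disks have been removed, the standard path between two points is the segment joining them, with its chord through each removed disk replaced by the shorter boundary arc. Its length is at most $\frac\pi2$ times that of the segment.

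\begin{lem}\label{SheetLem}
After translating $X$, there are rigid motions $\Psi_0=\mathrm{id},\Psi_1,\ldots,\Psi_N$ so that, for $0\leq k\leq l\leq N$,
\begin{equation}\label{CompareEqn}
|X-\Psi_k\circ Y_l|\leq C\sum_{m=k}^l\tau_m\quad\text{on }W_l.
\end{equation}
\end{lem}
\begin{proof}
Let $\Psi_k$ have linear part $\cR_k$ and satisfy $\Psi_k\circ Y_k=X$ at one point of $W_k$. Translate $X$ so that $\Psi_0=\mathrm{id}$. Since $r\geq\tau_k/M$, the integral of $r^{-2}$ along a standard path in $W_k$ is at most $C/\tau_k$. Hence \eqref{DiffEqn} gives $|X-\Psi_k\circ Y_k|\leq C\tau_k$ on $W_k$.

On $\gamma_k$, both $Y_{k-1}$ and $Y_k$ are within $C\tau_k$ of $Q_k$, by Lemma \ref{ModelLem}. It follows that $|\Psi_k(Q_k)-\Psi_{k-1}(Q_k)|\leq C\tau_k$. As the linear parts also differ by at most $C\tau_k$, we have $|\Psi_k-\Psi_{k-1}|\leq C\tau_k$ on $B_5$. For $\epsilon_0$ small, $B_5$ contains every $Y_l(W_l)$, and \eqref{CompareEqn} follows by summing.
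\end{proof}

\begin{lem}\label{LocalLem}
There is a $\Lambda=\Lambda(M)\geq M$ so that, for each $K\geq2$ and for $\epsilon_0$ small in terms of $M$ and $K$,
\begin{enumerate}
\item\label{Local1} $\Pi\circ X$ is injective on $W_k'=W_k\cap\set{r\geq\Lambda\tau_k}$;
\item\label{Local2} $X$ is injective on $\cN_k(K)$ and $|A|\geq\frac1{2\tau_k}$ along $\gamma_k$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{SigmaEqn} we may choose $\Lambda$ and then $\epsilon_0\leq\frac1{4M\Lambda}$ so that the right side of \eqref{SlopeEqn} is at most $\frac14|d\xi|$ on $W_k'$. Integrating along a standard path in $W_k'$ gives
\[
|\Pi X(\xi)-\Pi X(\xi')-(\xi-\xi')|\leq\tfrac\pi8|\xi-\xi'|,
\]
which proves Item \eqref{Local1}.

On $\cN_k(K)$ use the coordinate $w=(\xi_{k-1}-p_k)/\tau_k$. By Lemma \ref{TailLem} and Proposition \ref{PeriodProp}, $\psi_{k-1}=(1-\ii w^{-1}\jj)v_{k-1}+O(K\tau_k)$. Hence, by \eqref{SpinEqn},
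\[
\tau_k^{-1}\cR_{k-1}^{-1}\,dX=d\left(w+\frac1{\bar w},\,-2\log|w|\right)+O(K^2\tau_k)|dw|.
\]
The map in parentheses embeds $\set{K^{-1}\leq|w|\leq K}$ in a catenoid with $|A|=1/\sqrt2$ along $\set{|w|=1}$. Embeddings of a compact surface are open in the $C^1$ topology, and harmonic maps that are close in $C^1$ are close in $C^2$ in the interior. This proves Item \eqref{Local2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
We have already verified Item \eqref{MT5} and the lower bound in Item \eqref{MT1}. The rest of Item \eqref{MT1} is \eqref{CompareEqn} with $k=0$. Together with Lemma \ref{ModelLem}, it gives
\[
\dist(X,\cQ)\leq C(r+\sigma)\quad\text{on }W_k\qquad\text{and}\qquad|X-Q_k|\leq C\sigma\quad\text{on }\gamma_k.
\]
By \eqref{SlopeEqn}, $|\nabla x_3|\leq\min\set{1,C\sigma/r}$, and Item \eqref{MT2} follows. Moreover, $X(W_k\backslash W_k')\subset T_{C\sigma}(\cQ)$ after increasing $C$, so Items \eqref{MT3} and \eqref{MT4} follow from Lemma \ref{LocalLem}.

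It remains to show that $X$ is injective on $W$. Suppose $X(q)=X(q')$, where $q\in W_k$, $q'\in W_l$ and $k\leq l$. As $\Psi_k$ is an isometry, \eqref{CompareEqn} gives
\begin{equation}\label{CloseEqn}
|Y_k(q)-Y_l(q')|\leq C\sum_{m=k}^l\tau_m.
\end{equation}
If $l\geq k+2$, then \eqref{HeightEqn} and \eqref{ConfigEqn} imply
\[
u_l(q')-u_k(q)\geq t_l-t_{k+1}-C(\tau_{k+1}+\tau_l)\geq\left(2\log\frac1{\epsilon_0}-C\right)\sum_{m=k+1}^l\tau_m.
\]
As $\tau_k\leq M\tau_{k+1}$, this contradicts \eqref{CloseEqn} for $\epsilon_0$ small. If $l=k+1$, then \eqref{HeightEqn} and \eqref{CloseEqn} give
\[
\log\frac{|\xi_{l-1}(q)-p_l|}{\tau_l}+\log\frac{|\xi_l(q')-p_l|}{\tau_l}\leq C.
\]
Both terms are non-negative, so $q,q'\in\cN_l(K)$ for some $K=K(M)$. Finally, if $l=k$, then $|\xi_k(q)-\xi_k(q')|\leq C\tau_k$. In this case either both points lie in $W_k'$ or, after increasing $K=K(M)$, both lie in $\cN_k(K)$ or both lie in $\cN_{k+1}(K)$. Applying Lemma \ref{LocalLem} with this $K$ shows that $q=q'$.
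\end{proof}

\section{Constructions}

We first cut the surfaces of Theorem \ref{MainThm} down to a ball. Decreasing $\epsilon_0$, we may assume that $C\sigma\leq\frac1{10}$ and $|u_k|\leq\frac{11}{10}$. Then $X(\partial W)$ lies outside $\overline B_3$, while the connected set $\bigcup_k(W_k\cap\overline D_2)$ is mapped into $B_3$. On $X(W)\cap\partial B_3$ one has $|x_3|\leq\frac65$ and, by Item \eqref{MT2}, $|\nabla x_3|\leq\frac1{10}$. Hence $X(W)$ meets $\partial B_3$ transversally. For $\lambda>0$, let $\Sigma(\lambda)$ be the component of $\lambda X(W)\cap\overline B_{3\lambda}$ that contains the image of that connected set. It is a compact connected embedded minimal planar domain with boundary in $\partial B_{3\lambda}$. It contains all of the curves $\lambda X(\gamma_k)$ and agrees with $\lambda X(W)$ in $B_\lambda$.

In each construction below we only define $\Sigma_i$ for large $i$. The remaining terms may be taken to be flat disks.

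\begin{proof}[Proof of existence in Theorem \ref{ConnThm}]
For $s>0$ the set $\cS_s=\cS\cap\set{|x_3|\leq s}$ is compact. Choose $n_i\to\infty$ so slowly that, for large $i$, $\cS_{n_i}$ is non-empty and $T_1(\cS_{n_i})\subset B_{R_i/3}$. Fix such an $i\geq2$ and write $\lambda=R_i/3$, $\delta=1/i$ and $[\alpha,\beta]=x_3(\cS_{n_i})=I\cap[-n_i,n_i]$. Let $E$ be a finite $\delta$-dense subset of $\cS_{n_i}$.

All the necks will have the same small scale $\tau$. Set $\ell=4\lambda\tau\log(1/\tau)$ and $\lambda h_k=\alpha+k\ell$ for $0\leq k\leq N$, where $N$ is the largest integer with $\alpha+N\ell\leq\beta+\delta$. Each $\lambda t_k$ is within $2\delta$ of the height of a point of $E$. Moreover, when $\tau$ is small, each interval $[x_3(e),x_3(e)+\delta]$ with $e\in E$ contains more than $\#E$ of the numbers $\lambda t_k$. We may therefore choose $e_1,\ldots,e_N\in E$, using every point of $E$, so that $|x_3(e_k)-\lambda t_k|\leq2\delta$. Now choose
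\[
\lambda p_k\in\set{\Pi(e_k)+\delta,\ \Pi(e_k)-\delta}
\]
inductively so that $|\lambda p_k-\lambda p_{k-1}|\geq\delta$. Then $|\lambda Q_k-e_k|\leq3\delta$.

This is an $(M,\tau)$-configuration with $M=\lambda/\delta$, and $M$ does not depend on $\tau$. By \eqref{SigmaEqn}, Lemma \ref{ModelLem} and Theorem \ref{MainThm}, we may fix $\tau$ so small that the theorem applies, $C\lambda\sigma\leq\delta$, $2\lambda\tau\leq\ell\leq\delta^2$ and
\begin{equation}\label{FlatEqn}
|\lambda X(\xi)-(\lambda\xi,\lambda h_k)|\leq2\delta\quad\text{on }W_k.
\end{equation}
Let $\Sigma_i=\Sigma(\lambda)$.

Item \eqref{Conv1} of Definition \ref{ConvDef} follows from \eqref{FlatEqn}, since the $\lambda h_k$ are $\ell$-dense in $[\alpha,\beta+\delta]$. Item \eqref{Conv2} holds because $\lambda\cQ\subset T_{4\delta}(\cS)$ and $|\nabla x_3|\,\dist(\cdot,\lambda\cQ)\leq\delta$ on $\Sigma_i$. Each point of $\cS_{n_i}$ is within $5\delta$ of one of the curves $\lambda X(\gamma_k)$, along which $|A|\geq\delta^{-2}$. This gives Item \eqref{Conv3}. Hence $\Sigma_i$ converges to $(\cL_I,\cS)$. Items \eqref{CT1} and \eqref{CT4} of the theorem follow from Items \eqref{MT3}, \eqref{MT4} and \eqref{MT5} of Theorem \ref{MainThm}.

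We next verify Item \eqref{CT2}, which implies that the sequence is uniformly connected. By properness there are $r<r_1<r_2<r_3<r'$ with $\cS_{r_1}\subset B_{r_2}$. Let
\[
V_m=\set{\xi\in W_m:|(\lambda\xi,\lambda h_m)|<r_3}.
\]
When non-empty, this is a round disk from which at most two round disks with disjoint closures have been removed, so it is connected. For large $i$, \eqref{FlatEqn} gives $\lambda X(V_m)\subset\Sigma_i\cap B_{r'}$. It also shows that any two points of $\Sigma_i\cap B_r$ are images of points of some $V_k$ and $V_l$, where $k\leq l$ and $|\lambda h_k|,|\lambda h_l|\leq r+2\delta$. If $k<m\leq l$, then $|x_3(e_m)|\leq r+4\delta\leq r_1$, so $e_m\in B_{r_2}$ and $\gamma_m\subset V_{m-1}\cap V_m$. Hence $V_k\cup\cdots\cup V_l$ is connected, as required.

Finally, suppose that $|x_3(x_i^+)-x_3(x_i^-)|\geq c>0$ and that these points lie in the images of $W_k$ and $W_l$, with $k\leq l$. By \eqref{FlatEqn}, $l-k\geq(c-4\delta)\delta^{-2}$. For each $k<m<l$, a path joining the points must cross $W_m$ from $\gamma_m$ to $\gamma_{m+1}$. By Item \eqref{MT1} of Theorem \ref{MainThm}, each crossing has length at least $\frac14(\delta-2\lambda\tau)\geq\delta/8$. The total length is at least $(l-k-1)\delta/8$, which tends to infinity. This proves Item \eqref{CT3}.
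\end{proof}

The same construction with a fixed number of necks gives Theorem \ref{MultThm}.

\begin{proof}[Proof of existence in Theorem \ref{MultThm}]
Take $N=m-1$ and let $e_1,\ldots,e_N$ run through $\cS$, with repetitions if necessary. Set $\lambda h_k=k\ell$ and choose $p_k$ and $\tau$ as above, requiring also that $N\ell\leq\delta$. As before, $\Sigma_i$ converges to $(\cL_{\set0},\cS)$. Let $K\subset\Cx\backslash\Pi(\cS)$ be compact. For large $i$, \eqref{FlatEqn} and a degree argument show that each of the $m$ sheets $\lambda X(W_k)$ meets every vertical line over $K$. By Items \eqref{MT3} and \eqref{MT4} of Theorem \ref{MainThm}, each sheet does so exactly once and the resulting graphs are disjoint.
\end{proof}

To leave gaps between the leaves we use necks of different sizes, some of which escape to infinity.

\begin{proof}[Proof of Theorem \ref{AllThm}]
Suppose first that $I$ is a finite set with at least two elements and that each leaf contains at most one point of $\cS$. Fix $\eta>0$ less than a third of the smallest gap in $I$. Let $c_0<\cdots<c_N$ be the elements of $I\backslash x_3(\cS)$ together with the numbers $x_3(y)\pm\eta$ for $y\in\cS$. For large $\lambda$, set $h_k=c_k/\lambda$ and let $\tau_k$ be the small solution of the last equation in \eqref{ConfigEqn}. Then
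\[
\tau_k=(1+o(1))\frac{c_k-c_{k-1}}{4\lambda\log\lambda}\qquad\text{as }\lambda\to\infty.
\]
Call $k$ \emph{special} if $c_{k-1}=x_3(y)-\eta$ and $c_k=x_3(y)+\eta$ for some $y\in\cS$. In this case set $p_k=\Pi(y)/\lambda$, so that $\lambda Q_k=y$. Otherwise set $p_k=(-1)^k$. No two special indices are consecutive. Hence, for large $\lambda$, Theorem \ref{MainThm} applies with an $M$ that does not depend on $\lambda$. Moreover, $\lambda\sigma\to0$.

Consider the part of $W_k$ where $|\lambda\xi|$ is at most a fixed constant. If neither $k$ nor $k+1$ is special, then $c_k\in I$ and $\lambda u_k=c_k+O(\lambda\sigma)$ there. If $j\in\set{k,k+1}$ is special and $\lambda Q_j=y$, then \eqref{ExactEqn} gives
\[
|\lambda u_k-x_3(y)|\leq2\lambda\tau_j\log\frac{|\lambda\xi-\Pi(y)|}{\lambda\tau_j}+O(\lambda\sigma),
\]
which tends to $0$ uniformly because $\lambda\tau_j\to0$. The points $\lambda Q_k$ with $k$ not special leave every compact set. Thus Items \eqref{MT1}, \eqref{MT2} and \eqref{MT4} of Theorem \ref{MainThm} show that $\Sigma(\lambda)$ converges to $(\cL_I,\cS)$ as $\lambda\to\infty$.

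In general, for each large $n$ choose finite $\frac1n$-dense subsets of $I\cap[-n,n]$ and $\cS\cap\overline B_n$. Move the points of the second set vertically by less than $\frac1n$ so that their heights are distinct, and call the result $\cS^n$. Add these heights to the first set, together with one more height within $\frac1n$ of $I$ if necessary, to obtain a set $I^n$ with at least two elements. Let $\Sigma^n(\lambda)$ be the surfaces just constructed for $(I^n,\cS^n)$. Choose an increasing sequence $\lambda_n\to\infty$ so that the following holds for all $\lambda\geq\lambda_n$:
\begin{enumerate}
\item The part in $B_n$ of each of $\Sigma^n(\lambda)$ and $\Cx\times I^n$ is within $\frac1n$ of the other set;
\item $|\nabla x_3|\leq\frac1n$ on $\Sigma^n(\lambda)\cap B_n\backslash T_{1/n}(\cS^n)$;
\item $|A|\geq n$ at some point of $\Sigma^n(\lambda)\cap B_{1/n}(y)$, for each $y\in\cS^n$.
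\end{enumerate}
Let $\Sigma_i=\Sigma^{n_i}(R_i/3)$, where $n_i$ is the largest $n$ with $\lambda_n\leq R_i/3$. Since $n_i\to\infty$, these three properties imply the three conditions of Definition \ref{ConvDef}.
\end{proof}

\end{document}
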